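\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\title[Anosov actions without rank one factors]{Anosov actions without rank one factors\\ up to orbit equivalence}
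\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\kappa\geq 3$ we construct a transitive, real analytic Anosov action of $\R^\kappa$ which is not orbit equivalent to an algebraic action, and whose only non-trivial rank one factors, after any continuous time change on any finite cover, are circle rotations. This disproves the form of the Katok--Spatzier conjecture that allows for time changes, and the counterexamples contain an open set of actions. The examples are induced from a parabolic subgroup of $\PGL_3(\C)$. They carry three SRB measures, each describing Lebesgue typical orbits over one cone in $\R^\kappa$, and the way these cones meet rules out rank one factors.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\tau$ be a smooth, locally free Anosov action of $\R^\kappa$ on a closed connected manifold $\M$ (the definitions are recalled in Section~\ref{sec:def}). The action is \emph{algebraic} if it is conjugate to an action by right translations on a space $\Lambda\backslash L/K$, where $\Lambda$ is a cocompact lattice in a Lie group $L$ and the compact subgroup $K$ commutes with the translations. A \emph{rank one factor} of $\tau$ consists of a continuous flow $\psi$ on a compact metric space $Y$, a continuous surjection $\pi:\M\to Y$ and a non-zero linear form $\sigma$ on $\R^\kappa$ such that
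\[
\pi\circ\tau(a)=\psi_{\sigma(a)}\circ\pi,\qquad a\in\R^\kappa .
\]
We call the factor \emph{elementary} if $Y$ is a point or a single periodic orbit. Elementary factors are usually disregarded, since the suspension of any $\Z^\kappa$ action maps onto circle rotations. Katok and Spatzier conjectured that for $\kappa\geq2$ an Anosov action without rank one factors is algebraic up to a finite cover; see \cite[Conjecture 16.8]{Has} and \cite{SV}.

We show that this fails even if both the hypothesis and the conclusion are made independent of the parametrization of the orbits. Two continuous, locally free actions of $\R^\kappa$ are \emph{orbit equivalent} if some homeomorphism maps the orbits of one onto the orbits of the other. If this homeomorphism is the identity, each action is a \emph{time change} of the other.

\begin{theorem}\label{thm:main}
For every $\kappa\geq3$ there is a real analytic Anosov action $\tau$ of $\R^\kappa$ on a closed connected manifold $\M$, with real analytic stable and unstable bundles, which has the following property. If $\tau'$ is orbit equivalent to the lift of $\tau$ to a connected finite cover of $\M$, then:
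\begin{enumerate}
\item $\tau'$ is transitive;
\item every rank one factor of $\tau'$ is elementary;
\item $\tau'$ preserves no probability measure of full support. In particular, $\tau'$ is not algebraic.
\end{enumerate}
For $\kappa=4$ one can choose $\tau$ so that every factor in \textup{(2)} is a point.
\end{theorem}

Rank one factors have to be excluded in the conjecture because there are many non-algebraic Anosov flows (see for instance \cite{FW,FMP}), and one can take products of them. Vinhage \cite{Vin} discovered that excluding the factors of $\tau$ itself is not enough: suitable smooth time changes of a product of two Anosov flows have no smooth rank one factor and are not algebraic. Such time changes are studied further by Maldonado and Son \cite{MS}. They still have the orbits of a product, and the factors reappear when the time change is undone. To our knowledge, every non-algebraic example in the literature has a non-elementary rank one factor after a time change on a finite cover. This leaves the following form of the conjecture (compare the replacements proposed in \cite{Vin}).

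\begin{conj}
Let $\tau$ be a transitive smooth Anosov action of $\R^\kappa$, $\kappa\geq2$. If no time change of $\tau$, on any finite cover, has a non-elementary rank one factor, then $\tau$ is algebraic up to a finite cover and a time change.
\end{conj}

Theorem~\ref{thm:main} disproves this statement for all $\kappa\geq 3$, whatever regularity is required of the time changes and the factor maps. The orbit foliation of an Anosov action is smooth and normally hyperbolic, hence structurally stable \cite[Theorems 7.1 and 7.2]{HPS}. All nearby actions are therefore Anosov and orbit equivalent to the given one, which gives:

\begin{cor}
Let $\tau$ be as in Theorem~\ref{thm:main}. Every smooth action whose generating vector fields are sufficiently $C^1$ close to those of $\tau$ is a counterexample to the conjecture.
\end{cor}

The other natural way to repair the conjecture is to assume that the action is \emph{totally Anosov}, meaning that its transversely hyperbolic elements are dense in $\R^\kappa$. Vinhage's examples are time changes of totally Anosov actions, so one might hope to reduce the general case to this one by a time change. Our second result shows that this is impossible.

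\begin{theorem}\label{thm:total}
The action of $\R^4$ in the last assertion of Theorem~\ref{thm:main} can be chosen so that no smooth time change of it, on any finite cover, is totally Anosov.
\end{theorem}

The known positive results need further hypotheses. Rodriguez Hertz and Wang \cite{RHW}, building on Fisher, Kalinin and Spatzier \cite{FKS}, proved the conjecture for $\Z^\kappa$ actions on infranilmanifolds. On general manifolds there are the theorems of Kalinin--Spatzier \cite{KalS} and Damjanovi\'c--Xu \cite{DX}, and the classification of cone transitive, totally Cartan actions by Spatzier--Vinhage \cite{SV}. Our examples preserve no volume. They do not decide the conjecture for volume preserving, cone transitive or totally Anosov actions, nor for $\kappa=2$, nor for actions of $\Z^\kappa$.

The proof is related to the theory of SRB measures for Anosov actions of Guedes Bonthonneau, Guillarmou and Weich \cite{BGW}. They show that each Weyl chamber of a transitive action has its own SRB measure. This measure lives on an attractor and determines the averages of Lebesgue almost every orbit over the corresponding cone. We build an action for which the measure jumps: $\R^\kappa$ is divided into three convex cones, and the three SRB measures live on disjoint submanifolds. Along a typical orbit, any time change is then asymptotic to a piecewise linear map whose pieces are its means for the three measures. The boundary between the cones is shaped like the letter Y, and this forces the directions that act trivially on a rank one factor to enter one of the cones. Hence the factor is already the image of one of the attractors. On these the action is algebraic and has only elementary factors.

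The two ingredients of the construction are classical. The attractors are variants of the twisted Weyl chamber flows of Katok and Spatzier \cite{KS}. They are assembled by inducing from a parabolic subgroup, a procedure used by Stuck \cite{Stu} and Nevo--Zimmer \cite{NZ} in the study of actions of semisimple groups without invariant measure.

\medskip
\textbf{Outline of the paper.} Section~\ref{sec:prelim} relates time changes and rank one factors to the behaviour of typical orbits. Section~\ref{sec:hom} introduces the homogeneous spaces that serve as attractors. In Section~\ref{sec:induced} we construct the action and describe its SRB measures. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and Theorem~\ref{thm:total} in Section~\ref{sec:total}.

\section{Anosov actions, time changes and rank one factors}\label{sec:prelim}

\subsection{Anosov actions}\label{sec:def}

Let $\tau$ be a smooth, locally free action of a Euclidean space $\mf a\cong\R^\kappa$ on a closed connected Riemannian manifold $\M$, and let $E_0$ be the tangent bundle of the orbits. An element $a\in\mf a$ is \emph{transversely hyperbolic} if the flow $\tau(ta)$ preserves a continuous splitting $T\M=E_0\oplus E_s\oplus E_u$ and, for some $C,\nu>0$,
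\[
\|d\tau(ta)|_{E_s}\|+\|d\tau(-ta)|_{E_u}\|\leq Ce^{-\nu t},\qquad t\geq0 .
\]
The action is \emph{Anosov} if such an element exists. The transversely hyperbolic elements with a given splitting form an open convex cone $\W$, called a \emph{Weyl chamber}. The action is \emph{transitive} if it has a dense orbit.

By \cite[Theorem 1]{BGW}, each Weyl chamber $\W$ of a transitive Anosov action determines exactly one invariant probability measure whose conditional measures on stable leaves are absolutely continuous. This is the \emph{SRB measure} of $\W$. The averages of Lebesgue almost every orbit over proper subcones of $-\W$ converge to it.

In the rest of this section $\tau$ need not be Anosov.

\subsection{Time changes and their means}

Fix a time change $\tau'$ of $\tau$, that is, a continuous action of $\R^\kappa$ with discrete stabilizers and the same orbits. We include a proof of the following standard fact because $\tau'$ is only continuous.

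\begin{lemma}\label{lem:cocycle}
There is a continuous map $c:\mf a\times\M\to\R^\kappa$ such that
\begin{equation}\label{eq:cocycle}
\tau(a)x=\tau'(c(a,x))x,\qquad c(a+b,x)=c(a,\tau(b)x)+c(b,x).
\end{equation}
Each $c(\cdot,x)$ is a homeomorphism, its inverse $c'(\cdot,x)$ is jointly continuous, and for some $C>0$
\begin{equation}\label{eq:qi}
C^{-1}|a-b|-1\leq |c(a,x)-c(b,x)|\leq C(|a-b|+1).
\end{equation}
\end{lemma}

\begin{proof}
An orbit meets a flow box of $\tau$ in countably many plaques, so a path which stays in one orbit and in one flow box stays in one plaque. Hence $b\mapsto\tau'(b)x$ is continuous for the leaf topology. By invariance of domain it identifies the leaf with the quotient of $\R^\kappa$ by the stabilizer of $x$. Thus both orbit maps are universal coverings of the leaf, and there is a unique homeomorphism $c'(\cdot,x)$ with $c'(0,x)=0$ and $\tau'(b)x=\tau(c'(b,x))x$. By uniqueness, $c'$ and its inverse $c$ satisfy the cocycle identities over $\tau'$ and $\tau$.

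For $|b|$ small, uniformly in $x$, the path $\tau'(tb)x$, $0\leq t\leq1$, stays in a small plaque around $x$. Then $c'(b,x)$ is the unique short vector $a$ with $\tau(a)x=\tau'(b)x$, and it depends continuously on $(b,x)$. The cocycle identity gives continuity everywhere. The map $(b,x)\mapsto(c'(b,x),x)$ is now a continuous bijection between manifolds of the same dimension, so $c$ is continuous too.

Continuous cocycles over a compact space grow at most linearly. Applying this to $c$ and $c'$, and using $c(a,x)-c(b,x)=c(a-b,\tau(b)x)$, we get \eqref{eq:qi}.
\end{proof}

For an ergodic $\tau$-invariant probability measure $\mu$, put $c_\mu(a):=\int c(a,x)\,d\mu(x)$. A point $z\in\supp\mu$ is \emph{$\mu$-typical} if
\[
\lim_{t\to+\infty}t^{-1}c(ta,z)=c_\mu(a)\quad\text{for every }a\in\mf a .
\]

\begin{lemma}\label{lem:mean}
The $\mu$-typical points form an invariant set of full measure, and $c_\mu:\mf a\to\R^\kappa$ is a linear isomorphism.
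\end{lemma}

\begin{proof}
The map $c_\mu$ is continuous and additive, hence linear. For fixed $a$, the limit of $t^{-1}c(ta,z)$ exists almost everywhere by Birkhoff's theorem and has integral $c_\mu(a)$. The difference
\[
c(ta,\tau(b)z)-c(ta,z)=c(b,\tau(ta)z)-c(b,z)
\]
is bounded in $t$. So the limit is invariant under the whole action, and it equals $c_\mu(a)$ almost everywhere. We apply this to a countable dense set of elements $a$ and pass to all $a$ by the upper bound in \eqref{eq:qi}. The lower bound shows that $c_\mu$ is injective.
\end{proof}

\subsection{Rank one factors and asymptotic orbits}

Let $\mc C\subset\mf a$ be an open convex cone. We say that $x$ \emph{follows $z$ over $\mc C$} if $\dist(\tau(ta)x,\tau(ta)z)\to0$ as $t\to+\infty$, uniformly for $a$ in compact subsets of $\mc C$.

\begin{lemma}\label{lem:follow}
Suppose that $x$ follows a $\mu$-typical point over $\mc C$.
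\begin{enumerate}
\item For every $a\in\mc C$ we have $t^{-1}c(ta,x)\to c_\mu(a)$ as $t\to+\infty$.
\item Let $(Y,\psi,\pi,\sigma)$ be a rank one factor of $\tau'$. If $\sigma\circ c_\mu$ vanishes at some point of $\mc C$, then $\pi(x)\in\pi(\supp\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a bounded error, $c(ta,x)$ is the sum of $c(a,\tau(ja)x)$ over the integers $0\leq j<t$. Since $c(a,\cdot)$ is uniformly continuous, (1) follows.

The linear form $\sigma\circ c_\mu$ is non-zero by Lemma~\ref{lem:mean}. Under the assumption of (2) there are therefore $a_\pm\in\mc C$ with $\pm\sigma(c_\mu(a_\pm))>0$. By (1) and the intermediate value theorem, for each large $t$ there is $a_t$ in the segment $[a_-,a_+]$ with $\sigma(c(ta_t,x))=0$. Then $\pi(\tau(ta_t)x)=\pi(x)$, while the distance from $\tau(ta_t)x$ to $\supp\mu$ tends to $0$.
\end{proof}

\section{A family of homogeneous spaces}\label{sec:hom}

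All Lie groups and Lie algebras are regarded as real. Let $G:=\PGL_3(\C)$ act on the right on the projective plane $\C\mathbb P^2$ of row vectors, and let $e_1,e_2,e_3$ be the coordinate points. The stabilizer of $e_3$ is
\[
P=\Big\{\begin{pmatrix}g&y\\0&1\end{pmatrix}\ \Big|\ g\in\GL_2(\C),\ y\in\C^2\Big\}.
\]
We write $\mf d\subset\mf p$ for the real diagonal matrices $d=\diag(d_1,d_2,d_3)$ modulo scalars, and $Z\subset P$ for the $2$-torus of diagonal matrices with entries of modulus one. Our aim is a compact space on which $P$ acts together with a commuting abelian group $H$, in such a way that $H$ is hyperbolic transversally to the orbits of $P\times H$.

\subsection{The construction}

Let $V$ be the space of complex $3\times n$ matrices. For a closed connected subgroup $R\subset\SL_n(\R)$ set
\[
L:=(\SL_3(\C)\times R)\ltimes V,\qquad (g,r)\cdot v=gvr^{-1}.
\]
We consider two cases.
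\begin{enumerate}
\item[(I)] $\kappa\geq3$, and $R$ is a group of positive diagonal matrices of dimension $\kappa-2$.
\item[(II)] $\kappa=4$, $n=3$ and $R=\SL_3(\R)$.
\end{enumerate}
In both cases let $\mf a$ be the space of pairs $(s,\lambda)$ of real diagonal matrices in $\mf{sl}_3(\C)\oplus\mf r$. It has dimension $\kappa$, and $\ad\mf a$ is diagonalizable over $\R$. The weight of the entry $(i,j)$ of $V$ is
\[
\chi_{ij}(s,\lambda)=s_i-\lambda_j .
\]

\begin{lemma}\label{lem:lattice}
In case \textup{(II)}, and for a suitable choice of $n$ and $R$ in case \textup{(I)}, the following hold.
\begin{enumerate}
\item $L$ has a torsion free cocompact lattice $\Lambda$ which meets $\exp\mf a$ in a lattice.
\item $\mf r$ contains a diagonal matrix $\lambda^0$ with $\lambda^0_1>0>\lambda^0_j$ for all $j\geq2$. In case \textup{(II)} its entries can be taken distinct.
\end{enumerate}
\end{lemma}

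\begin{proof}
The field $\mathbb E=\Q(\cos\frac{2\pi}7)$ is totally real and cyclic of degree $3$. Let $\theta$ generate its Galois group. We identify $e\in\mathbb E$ with $\diag(e,\theta e,\theta^2e)$ and put
\[
u=\begin{pmatrix}0&1&0\\0&0&1\\2&0&0\end{pmatrix},\qquad
\mc O=\mc O_{\mathbb E}+\mc O_{\mathbb E}u+\mc O_{\mathbb E}u^2 .
\]
Then $\mc O$ is a ring of matrices with entries in $\mc O_{\mathbb E}$, and a lattice in the space of real $3\times3$ matrices. The prime $2$ is inert in $\mathbb E$, so it is not a norm, and the cyclic algebra $D=\mc O\otimes\Q$ is a division algebra. Since its degree is odd, $D\otimes\Q(\sqrt{-1})$ is a division algebra as well. By Godement's compactness criterion (see \cite{Mor}), the elements of determinant one in $\mc O$ and in $\mc O[\sqrt{-1}]$ form cocompact lattices in $\SL_3(\R)$ and $\SL_3(\C)$. Let $\Gamma$ be a torsion free subgroup of finite index in the latter. By Dirichlet's unit theorem for $\mathbb E$, it meets the group of positive diagonal matrices of determinant one in a lattice.

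We take $\Lambda=(\Gamma\times\Delta)\ltimes V_\Z$, with $\Delta\subset R$ and $V_\Z\subset V$ as follows. In case (II) let $\Delta=\Gamma\cap\SL_3(\R)$, $V_\Z=\mc O[\sqrt{-1}]$ and $\lambda^0=\diag(3,-1,-2)$.

In case (I) choose a totally real field $\mathbb F\supset\mathbb E$ of degree $n\geq\kappa-1$, with real embeddings $\iota_1,\dots,\iota_n$. By the Skolem--Noether theorem there are $g_j\in\GL_3(\R)$ with $g_j\iota_j(\delta)=\delta g_j$ for all $\delta\in D$, where $\iota_j$ is applied entrywise. Send $x\in\mc O_{\mathbb F}^3$ to the matrix with columns $g_j\iota_j(x)$. The image is a lattice in the space of real $3\times n$ matrices. It is stable under left multiplication by $\mc O$, and under right multiplication by $\diag(\iota_j(\epsilon))$ for each unit $\epsilon$ of $\mathbb F$. Let $V_\Z$ be its span over $\Z[\sqrt{-1}]$.

By Dirichlet's theorem the totally positive units of $\mathbb F$ have rank $n-1\geq\kappa-2$, and one of them, $\epsilon_0$, satisfies $\iota_1(\epsilon_0)>1>\iota_j(\epsilon_0)$ for $j\geq2$. Let $\Delta$ be the group of diagonal matrices given by a subgroup of rank $\kappa-2$ containing $\epsilon_0$. We let $\mf r$ be the real span of $\log\Delta$, and $\lambda^0=\diag(\log\iota_j(\epsilon_0))$.
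\end{proof}

We embed $P$ in $L$ by sending $g\in\GL_2(\C)$ to $\diag(g,(\det g)^{-1})\in\SL_3(\C)$, and $y\in\C^2$ to the matrix in $V$ whose entries $(1,1)$ and $(2,1)$ are $y_1$ and $y_2$ and whose other entries vanish. Set
\[
\mf h:=\{(s,\lambda)\in\mf a\mid s=\lambda_1\diag(1,1,-2)\},\qquad H:=\exp\mf h .
\]
Then $H$ commutes with $P$, and $\mf a=\mf d\oplus\mf h$. We write the elements of $\mf a$ as $a=d+h$. With this notation
\begin{equation}\label{eq:alpha}
\chi_{11}(a)=d_1-d_3 .
\end{equation}

Let $h_0\in\mf h$ be the element with $\lambda=\lambda^0$. On $\mf{sl}_3(\C)$ the kernel of $\ad h_0$ is the copy of $\mf{gl}_2(\C)$, and on $\mf r$ it consists of the diagonal matrices. On $V$ the eigenvalues are $\lambda^0_1-\lambda^0_j$ in the first two rows, which vanish only for $j=1$. In the last row they are $-2\lambda^0_1-\lambda_j^0$, which are negative because $\lambda_j^0\geq-\lambda_1^0$. Hence $\ker\ad h_0=\mf p\oplus\mf h$, and
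\begin{equation}\label{eq:splitl}
\mf l=\mf l^+\oplus\mf l^-\oplus\mf p\oplus\mf h ,
\end{equation}
where $\mf l^+$ and $\mf l^-$ are the sums of the eigenspaces of $\ad h_0$ with positive and negative eigenvalues. Both are invariant under $\Ad(P)$.

\subsection{Rank one factors of the homogeneous action}

Let $X:=\Lambda\backslash L$ and let $X'$ be a connected finite cover of $X$. It is a homogeneous space of the universal cover $\widetilde L$ and carries an invariant Haar probability measure. The space $\mf a$ acts on $X'$ by right translations. By Lemma~\ref{lem:lattice} this action has a compact orbit $T$.

For $b\in\mf a$, decompose $\mf l=\mf l_b^+\oplus\mf l_b^0\oplus\mf l_b^-$ according to the signs of the eigenvalues of $\ad b$, and let $U_b:=\exp\mf l_b^+\subset\widetilde L$.

\begin{lemma}\label{lem:dense}
The group $H$ acts ergodically on $X'$. Every linear hyperplane of $\mf a$ contains an element $b$ such that $TU_b$ is dense in $X'$.
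\end{lemma}

\begin{proof}
Call $b=(s,\lambda)$ \emph{admissible} if $s\neq0$ and, in case (II), also $\lambda\neq0$. The other elements form at most two subspaces of codimension $2$. So every hyperplane contains an admissible element. The element $h_0$ is admissible too.

Let $b$ be admissible. The subalgebra generated by $\mf l_b^+$ and $\mf l_b^-$ is normalized by $\mf l^0_b$, so it is an ideal of $\mf l$. It meets $\mf{sl}_3(\C)$ non-trivially, hence contains $\mf{sl}_3(\C)$ and $V=[\mf{sl}_3(\C),V]$. In case (II) it also contains $\mf r$. In both cases the corresponding connected normal subgroup $L'$ satisfies $HL'=\widetilde L$. By Mautner's lemma, an $L^2$ function invariant under $\exp(\R b)$ is invariant under $\exp\mf l_b^\pm$, and thus under $L'$. Taking $b=h_0$ proves that $H$ is ergodic.

For the second assertion we use the classical thickening argument of Margulis. Choose a scalar product on $\mf l$ for which the eigenspaces of $\ad b$ are orthogonal, and let $B$ be the exponential of a small open ball about $0$ in $\mf l^0_b\oplus\mf l_b^-$. The set $O=TU_bB$ is open and contains $T$. Since $\exp(tb)B\exp(-tb)\subset B$ for $t\geq0$, we have $O\exp(-tb)\subset O$. As Haar measure is finite and invariant, $O$ is invariant under $\exp(\R b)$ up to null sets, and therefore under $L'$. The set $OL'$ is a countable union of translates of $O$, and it contains $TL'=THL'=X'$. So $O$ has full measure, and is dense. Letting the radius of the ball tend to $0$, we see that $TU_b$ is dense.
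\end{proof}

\begin{prop}\label{prop:fibre}
Let $(Y,\psi,\pi,\sigma)$ be a rank one factor of a time change of the action of $\mf a$ on $X'$. Then the factor is elementary. In case \textup{(II)}, $Y$ is a point.
\end{prop}

\begin{proof}
Let $c$ be the cocycle of the time change and $\nu$ the invariant probability measure on $T$. By Lemma~\ref{lem:mean}, all points of $T$ are $\nu$-typical. Choose $b$ in the hyperplane $\ker(\sigma\circ c_\nu)$ as in Lemma~\ref{lem:dense}. Let $\mc C\ni b$ be the open convex cone on which all weights of $\mf l_b^+$ are positive. For $z\in T$ and $u\in U_b$ we have
\[
zu\exp(ta)=z\exp(ta)\cdot\big(\exp(-ta)\,u\exp(ta)\big),
\]
so $zu$ follows $z$ over $\mc C$. Lemma~\ref{lem:follow} gives $\pi(TU_b)\subset\pi(T)$. By density $Y=\pi(T)$, which is the $\psi$-orbit of $\pi(z)$.

The stabilizer of $z$ in $\mf a$ is a lattice, so it contains an element $\gamma$ with $\sigma(c_\nu(\gamma))\neq0$. From $c(m\gamma,z)=m\,c(\gamma,z)$ for integers $m$ we get $c(\gamma,z)=c_\nu(\gamma)$. Thus $\pi(z)$ is fixed by $\psi$ at the non-zero time $\sigma(c_\nu(\gamma))$, and the factor is elementary.

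Suppose that we are in case (II) and that $Y$ is a circle. Then $\pi$ maps the loop $z\exp(t\gamma)$, $0\leq t\leq1$, to a loop of non-zero degree, so $\pi_1(X')$ has a non-zero homomorphism to $\Z$. As $\pi_1(L)$ is finite, this descends to a non-zero homomorphism $\phi$ on a subgroup of finite index in $\Lambda$. That subgroup contains a finite index subgroup of the form $(\Gamma_1\times\Delta_1)\ltimes mV_\Z$. Lattices in $\SL_3(\C)$ and $\SL_3(\R)$ have Kazhdan's property (T) (see \cite{Mor}), so $\phi$ vanishes on $\Gamma_1\times\Delta_1$. Its restriction to $mV_\Z$ extends to a $\Gamma_1$-invariant real linear form on $V$. This form is zero, because $\Gamma_1$ contains a positive diagonal matrix without the eigenvalue $1$. Hence $\phi=0$, a contradiction.
\end{proof}

\section{The induced action and its SRB measures}\label{sec:induced}

\subsection{The Anosov property and transitivity}

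Let $\widetilde\M$ be the quotient of $X\times G$ by the free and proper action $p\cdot(x,g)=(xp^{-1},pg)$ of $P$. We write $[x,g]$ for its points, so that $[xp,g]=[x,pg]$. The map
\[
q:\widetilde\M\to\C\mathbb P^2,\qquad q([x,g])=e_3g,
\]
is a fibre bundle with fibre $X$. In particular $\widetilde\M$ is closed and connected. Since $H$ commutes with $P$, the group $G\times H$ acts on the right by $[x,g]\cdot(g',h')=[xh',gg']$. We define
\[
\tau(d+h)[x,g]:=[x\exp h,\ g\exp d],\qquad d+h\in\mf a .
\]

The torus $Z\subset G$ commutes with $\tau$ and acts freely. Indeed, if $[x,g\zeta]=[x,g]$ with $\zeta\in Z$, then $p=g\zeta g^{-1}$ lies in $P$ and fixes $x$. It generates a relatively compact subgroup of a conjugate of $\Lambda$, which is discrete and torsion free, so $p=1$. Hence $\tau$ descends to a real analytic action, still denoted by $\tau$, on the closed connected manifold
\[
\M:=\widetilde\M/Z .
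\]
This is the action of Theorem~\ref{thm:main}. We have $\dim\M=\dim L+2$. This equals $37$ in case (I) with $\kappa=n=3$, and $44$ in case (II).

\begin{prop}\label{prop:anosov}
The action $\tau$ on $\M$ is locally free and Anosov, with real analytic stable and unstable bundles.
\end{prop}

\begin{proof}
Identify the tangent spaces of $X$ with $\mf l$ by means of left invariant vector fields. The $\Ad(P)$-invariant subspaces $\mf l^\pm$ project to real analytic subbundles $F^\pm$ of $T\widetilde\M$, which are invariant under $G\times H$. By \eqref{eq:splitl},
\begin{equation}\label{eq:splitM}
T\widetilde\M=F^+\oplus F^-\oplus\mf g\oplus\mf h ,
\end{equation}
where $\mf g\oplus\mf h$ is the trivial bundle spanned by the generators of $G\times H$. In particular $G\times H$ acts locally freely, and so does $\mf a$ on $\M$.

Let $K\subset G$ be a compact set with $PK=G$. At the points $[x,g]$ with $g\in K$, a fixed Riemannian norm on $F^\pm$ is uniformly comparable to a fixed norm on $\mf l^\pm$. The map $\tau(th_0)$ does not change $g$ and acts on $\mf l^\pm$ by $e^{-t\ad h_0}$. Thus there are $C,\nu>0$ with
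\[
\|d\tau(\pm th_0)|_{F^\pm}\|\leq Ce^{-\nu t},\qquad t\geq0 .
\]
By compactness there is also $C'>0$ such that the derivative of $\tau(d)$ has norm at most $e^{C'|d|}$ for all $d\in\mf d$.

Choose $d$ with distinct entries and $C'|d|<\nu$, and put $a_0=d+h_0$. The flow $\tau(ta_0)$ contracts $F^+$ and expands $F^-$ uniformly. It acts trivially on $\mf h$ and by $e^{-t\ad d}$ on $\mf g$. Now $\mf g$ is the sum of $\mf d$, the Lie algebra of $Z$, and the root spaces $\mf g_{ij}$, $i\neq j$, on which $\ad d$ is multiplication by $d_i-d_j$. All these summands are $Z$-invariant. Hence $a_0$ is transversely hyperbolic on $\M$, and its stable and unstable bundles are the projections of
\[
F^+\oplus\bigoplus_{d_i>d_j}\mf g_{ij}\qquad\text{and}\qquad F^-\oplus\bigoplus_{d_i<d_j}\mf g_{ij}.\qedhere
\]
\end{proof}

From now on we fix a connected finite cover $\M'$ of $\M$. Let $\widehat\M\to\M'$ be the pull-back of the principal $Z$-bundle $\widetilde\M\to\M$. Then $\widehat\M$ is a connected finite cover of $\widetilde\M$. We keep the notation $\tau$ for the lifted actions, and $q$ for the projection $\widehat\M\to\C\mathbb P^2$. Since $\C\mathbb P^2$ is simply connected, the fibres of $q$ are connected finite covers of $X$. Let
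\[
\Omega:=q^{-1}\big(\{[\xi_1:\xi_2:\xi_3]\mid\xi_1\xi_2\xi_3\neq0\}\big).
\]
This is an open dense subset of $\widehat\M$ of full Lebesgue measure.

\begin{prop}\label{prop:transitive}
Lebesgue almost every orbit of $\tau$ is dense in $\M'$.
\end{prop}

\begin{proof}
The diagonal group $Z\exp\mf d$ acts simply transitively on $q(\Omega)$. Hence $(x,d)\mapsto\tau(d)x$ induces a diffeomorphism from $q^{-1}([1:1:1])\times\mf d$ onto $\Omega/Z$. By Lemma~\ref{lem:dense}, almost every $H$-orbit in the fibre $q^{-1}([1:1:1])$ is dense in that fibre. The corresponding $\tau$-orbits are dense in $\Omega/Z$.
\end{proof}

\subsection{The three SRB measures}

For $i=1,2,3$ let $X_i:=q^{-1}(e_i)\subset\widehat\M$. Let $w_3\in G$ be the identity, and let $w_1,w_2\in G$ be the permutation matrices of the transpositions $(13)$ and $(23)$. They act linearly on $\mf a$ by $w_i(d+h):=w_idw_i^{-1}+h$. In $\widetilde\M$ we have
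\begin{equation}\label{eq:vertex}
\tau(a)[x,w_i]=[x\exp(w_i(a)),w_i].
\end{equation}
So $X_i$ is invariant. Up to the automorphism $w_i$ of $\mf a$, the restriction of $\tau$ to $X_i$ is one of the homogeneous actions of Section~\ref{sec:hom}. Its Haar measure $\mu_i$ is ergodic by Lemma~\ref{lem:dense}. To $\mu_i$ we attach the open convex cone
\[
\mc C_i:=\{d+h\in\mf a\mid d_i>d_j\text{ for both }j\neq i\}.
\]
The three cones are disjoint and their union is dense. For $i\neq j$, the common wall $\overline{\mc C_i}\cap\overline{\mc C_j}$ spans the hyperplane $\{d_i=d_j\}$.

\begin{rem}
Let $a_0$ be as in the proof of Proposition~\ref{prop:anosov}, with $-a_0\in\mc C_i$. Along $X_i$ its stable bundle is tangent to $X_i$, and integrates to the orbits of a subgroup of $\widetilde L$. So the image of $\mu_i$ in $\M'$ has smooth conditional measures on stable leaves, and it is the SRB measure of the Weyl chamber of $a_0$. We need to know that $\mu_i$ governs typical orbits over all of $\mc C_i$, which is larger than a chamber. We therefore prove directly the version of the basin statement of \cite{BGW} that we shall use.
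\end{rem}

\begin{prop}\label{prop:shape}
Let $c$ be the cocycle of a time change of $\tau$ on $\widehat\M$.
\begin{enumerate}
\item For each $i$, Lebesgue almost every $x\in\widehat\M$ follows a $\mu_i$-typical point over $\mc C_i$.
\item There is a homeomorphism $\bar c:\mf a\to\R^\kappa$ which coincides with the linear map $c_{\mu_i}$ on $\overline{\mc C_i}$ for $i=1,2,3$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N_i:=\exp\big(\bigoplus_{j\neq i}\mf g_{ij}\big)\cong\C^2$. This group acts simply transitively on the affine chart $\{\xi_i\neq0\}$. It is simply connected, so its action lifts to $\widehat\M$. Hence $(z,u)\mapsto zu$ is a diffeomorphism from $X_i\times N_i$ onto an open set of full measure. For $a=d+h$,
\[
\tau(ta)(zu)=(\tau(ta)z)\cdot\big(\exp(-td)\,u\exp(td)\big).
\]
The conjugation multiplies the entry $(i,j)$ of $u$ by $e^{t(d_j-d_i)}$. Thus $zu$ follows $z$ over $\mc C_i$. Since $\mu_i$-almost every $z$ is typical, Fubini's theorem gives (1).

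Fix a point $x$ which satisfies (1) for all three values of $i$, and put $c_t(a):=t^{-1}c(ta,x)$. By Lemma~\ref{lem:follow}, $c_t\to c_{\mu_i}$ pointwise on $\mc C_i$ as $t\to+\infty$. By \eqref{eq:qi},
\[
C^{-1}|a-b|-t^{-1}\leq|c_t(a)-c_t(b)|\leq C|a-b|+Ct^{-1}.
\]
Hence $c_t$ converges locally uniformly on $\mf a$ to a bi-Lipschitz embedding $\bar c$, which agrees with $c_{\mu_i}$ on $\overline{\mc C_i}$. Each $c_t$ is onto. For a given $b\in\R^\kappa$ the points $c_t^{-1}(b)$ stay bounded as $t\to+\infty$, and each accumulation point $a$ satisfies $\bar c(a)=b$. So $\bar c$ is onto as well.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The three assertions are invariant under topological conjugacy, so we may assume that $\tau'$ is a time change of $\tau$ on $\M'$. Assertion (1) follows from Proposition~\ref{prop:transitive}.

For the other two we pass to $\widehat\M$. Let $c'$ be the inverse cocycle of Lemma~\ref{lem:cocycle}, and write $\bar x\in\M'$ for the image of $x\in\widehat\M$. The formula
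\[
\tau'(b)x:=\tau(c'(b,\bar x))x
\]
defines a time change of $\tau$ on $\widehat\M$ which commutes with $Z$ and covers the given one. Its cocycle is the pull-back of $c$. A rank one factor on $\M'$ is also one on $\widehat\M$. An invariant probability measure of full support on $\M'$ has a $Z$-invariant lift with the same properties. It is thus enough to prove (2) and (3) on $\widehat\M$.

\subsection{Rank one factors}

Let $(Y,\psi,\pi,\sigma)$ be a rank one factor of $\tau'$, and put
\[
\beta:=\sigma\circ\bar c,\qquad \beta_i:=\sigma\circ c_{\mu_i}.
\]
Each $\beta_i$ is a non-zero linear form by Lemma~\ref{lem:mean}. The function $\beta$ is continuous and equals $\beta_i$ on $\overline{\mc C_i}$. It takes both signs because $\bar c$ is onto.

We claim that for some $i$ the form $\beta_i$ vanishes at a point of the open cone $\mc C_i$. Otherwise $\beta$ has a constant sign on each of the three cones, and these signs are not all equal. Then there is one cone $\mc C_i$ whose sign is opposite to that of both other cones. By continuity $\beta_i$ vanishes on both walls of $\mc C_i$. These span two distinct hyperplanes, so $\beta_i=0$, a contradiction.

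Fix such an $i$. By Proposition~\ref{prop:shape}(1) and Lemma~\ref{lem:follow}(2), we have $\pi(x)\in\pi(X_i)$ for Lebesgue almost every $x$. Since $\pi(X_i)$ is closed, it follows that $Y=\pi(X_i)$. Thus $Y$ is a rank one factor of the restriction of $\tau'$ to $X_i$. By \eqref{eq:vertex} and Proposition~\ref{prop:fibre}, it is elementary, and in case (II) it is a point. This proves (2) and the last assertion of the theorem.

\subsection{Invariant measures}

Let $m$ be a $\tau'$-invariant probability measure and let $K\subset\Omega$ be compact. The group $\exp\mf d$ acts properly on $q(\Omega)$. So there is a constant $C_K$, independent of $x$, such that $|d-d'|\leq C_K$ whenever $\tau(d+h)x$ and $\tau(d'+h')x$ both lie in $K$. For $t\geq1$ the set
\[
\{a\in\mf a\mid |a|\leq t,\ \tau(a)x\in K\}
\]
is therefore covered by $O(t^{\kappa-2})$ unit balls, uniformly in $x$. Let $B_t$ be the ball of radius $t$ about $0$ in $\R^\kappa$. By \eqref{eq:cocycle} and \eqref{eq:qi}, the set of $b\in B_t$ with $\tau'(b)x\in K$ has volume $O(t^{\kappa-2})$. Integrating in $x$ and using the invariance of $m$, we find
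\[
m(K)\,\mathrm{vol}(B_t)=O(t^{\kappa-2}).
\]
Hence $m(K)=0$, and $m$ vanishes on the open dense set $\Omega$. An algebraic action preserves the image of Haar measure, which has full support. This proves (3). Together with Proposition~\ref{prop:anosov} it completes the proof of Theorem~\ref{thm:main}.\qed

\section{Application to totally Anosov time changes}\label{sec:total}

To prove Theorem~\ref{thm:total} we compare the Lyapunov exponents of two of the SRB measures. We work in case (II). Suppose that a smooth time change $\tau'$ of $\tau$ on $\M'$ is totally Anosov. We lift it to $\widehat\M$ as in Section~\ref{sec:proof} and write $c_i:=c_{\mu_i}$.

By \eqref{eq:splitM}, the pull-back to $X_i$ of the normal bundle $T\M'/E_0$ is trivial with fibre
\[
\mf l^+\oplus\mf l^-\oplus\bigoplus_{j\neq k}\mf g_{jk}.
\]
By \eqref{eq:vertex}, $\tau(a)$ acts by $e^{-\ad w_i(a)}$ on $\mf l^\pm$ and by $e^{-\ad d}$ on the root spaces. The weights coming from $\mf g$, $\mf{sl}_3(\C)$ and $\mf r$ occur in opposite pairs with equal multiplicities. The remaining weights are the seven forms $\chi_{jk}$ with
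\[
(j,k)\in I:=\{1,2,3\}^2\setminus\{(1,1),(2,1)\},
\]
each with real multiplicity $2$. So over $X_i$ the number of negative exponents of the flow $\tau(ta)$, minus the number of positive ones, is $J(w_i(a))$, where
\[
J(a):=2\sum_{(j,k)\in I}\sign\chi_{jk}(a).
\]

The cocycle $c$ is smooth by the implicit function theorem. Differentiating the first identity in \eqref{eq:cocycle} shows that $\tau(a)$ and $\tau'(c(a,x))$ induce the same map on the normal space at $x$. Let $b$ be transversely hyperbolic for $\tau'$, with stable and unstable bundles $E_s'$ and $E_u'$. Let $z$ be $\mu_i$-typical and put $a=c_i^{-1}(b)$. Then $c(ta,z)=tb+o(t)$. On the normal space at $z$, the maps induced by $\tau'(tb)$ and $\tau(ta)$ thus differ by a factor which, together with its inverse, has norm $e^{o(t)}$. The two flows have the same exponents there, and taking $i=3$ and $i=1$ gives
\[
J(c_3^{-1}(b))=\dim E'_s-\dim E'_u=J(w_1(c_1^{-1}(b))).
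\]
Since such elements $b$ are dense, we have $J=J\circ\Theta$ on a dense subset of $\mf a$, where
\[
\Theta:=w_1\circ c_1^{-1}\circ c_3 .
\]

The only linear relations among the coordinates on $\mf a$ are $s_1+s_2+s_3=0$ and $\lambda_1+\lambda_2+\lambda_3=0$. So the seven forms $\chi_{jk}$ are pairwise non-proportional, and the same holds for the forms $\chi_{jk}\circ\Theta$. Comparing the jumps of $J$ and $J\circ\Theta$ across hyperplanes, we find for each $(j,k)\in I$ a pair $(j',k')\in I$ and a number $r>0$ with $\chi_{jk}\circ\Theta=r\chi_{j'k'}$.

By Proposition~\ref{prop:shape}, $c_1$ and $c_3$ agree on the hyperplane $\{d_1=d_3\}$, which $w_1$ fixes pointwise. By \eqref{eq:alpha}, $\Theta$ is therefore the identity on $\ker\chi_{11}$, and $\chi_{jk}\circ\Theta=\chi_{jk}+\rho\chi_{11}$ for some $\rho\in\R$ depending on $(j,k)$. Separating the variables $s$ and $\lambda$, we obtain
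\[
s_j+\rho s_1=rs_{j'},\qquad \lambda_k+\rho\lambda_1=r\lambda_{k'} .
\]
Suppose that $j\neq1$. On the line $s_1=0$ we have $s_3=-s_2$. As $r>0$, the first equation forces $j'=j$ and $r=1$, and then $\rho=0$. If $j=1$, then $k\neq1$ and the second equation gives $\rho=0$ in the same way.

Thus $\Theta$ fixes all seven forms. They span $\mf a^*$, so $\Theta$ is the identity and $c_3=c_1\circ w_1$. For $a\in\mc C_3$ we have $w_1(a)\in\mc C_1$, and hence
\[
\bar c(a)=c_3(a)=c_1(w_1(a))=\bar c(w_1(a)).
\]
This contradicts the injectivity of $\bar c$, and Theorem~\ref{thm:total} follows.\qed

\end{document}
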